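\documentclass[a4paper]{article}
\usepackage[english]{babel}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{question}{Question}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ad}{Ad}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\A{\mathfrak{A}}
\def\cP{\mathcal{P}}
\def\cM{\mathcal{M}}
\def\av{\mathsf{m}}

\title{Stability of hyperlinear approximations of limit groups\\ and cyclic amalgams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every hyperlinear approximation of a limit group is close, in the normalized Hilbert-Schmidt norm, to a sequence of representations of asymptotically the same dimension. The same holds for hyperbolic groups built from free groups by amalgamated free products and HNN extensions over cyclic subgroups. For hyperbolic graphs of free groups with cyclic edge groups the dimension need not change at all. One of our tools converts Hilbert-Schmidt errors into errors of small rank whenever the presentation complex has no second $\ell^2$-homology.
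\end{abstract}

\section{Introduction}

Suppose that some unitary matrices satisfy the relations of a group $G$ up to a small error in the normalized Hilbert-Schmidt norm. The group is $HS$-stable if such matrices are always near a representation. It is flexibly $HS$-stable \cite{BL} if this is true after the dimension $d$ is enlarged to $(1+o(1))d$, and very flexibly $HS$-stable if any enlargement is allowed.

Among almost representations a special role is played by hyperlinear approximations, that is, by those whose traces tend to the regular character. They describe the embeddings of the von Neumann algebra $L(G)$ into matrix ultraproducts, and they are the ones that matter when stability is used to compare hyperlinearity with residual finiteness. As in \cite{AP,Do}, we add the word ``weakly'' when only these have to be corrected.

The known non-amenable $HS$-stable groups are rather special. They include virtually free groups \cite{GS2}, one-relator groups with center \cite{HS} and some graph products \cite{Sp}. Gerasimova and Shchepin \cite{GS} obtained many more examples, stable or flexibly stable, as amalgamated free products and HNN extensions over finite subgroups. Their method has two parts: the multiplicities on the edge group are matched by adding a small representation, and then the two restrictions are identified by a unitary close to $1$. Both parts break down when the edge group is $\Z$. There are now uncountably many multiplicities, and two close unitaries with the same spectrum need not be conjugate by a unitary close to $1$. Some restriction on infinite edge groups is certainly needed, since $\Z^2\rtimes SL_2(\Z)$ is an amalgam of two virtually abelian groups and is not weakly flexibly $HS$-stable (\cite{ISW}, see also \cite{Do}).

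We treat infinite cyclic edge groups. Say that a group has a \emph{cyclic hierarchy} if it is obtained from finitely generated free abelian groups by finitely many amalgamated free products and HNN extensions over trivial or infinite cyclic subgroups. All limit groups have one (\cite{KM}, Section 4 of \cite{Se}). The closest earlier result is due to Fournier-Facio and Willett \cite{FW}, who proved that limit groups, among many others, are very flexibly stable. Their theorem applies to all almost representations, but it gives no bound on the dimension of the correction. In permutations, flexible stability of surface groups was proved in \cite{LLM}. Our main result shows that for hyperlinear approximations a negligible enlargement is enough.

\begin{theorem*}[Theorem~\ref{main}]
Limit groups, and hyperbolic groups with a cyclic hierarchy, are weakly flexibly $HS$-stable.
\end{theorem*}

When the vertex groups are free we can keep the dimension. The next result applies, for instance, to every amalgam $F*_{u=v}F'$ of two finitely generated free groups in which $u$ is not a proper power.

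\begin{theorem*}[Theorem~\ref{strict}]
If the fundamental group of a finite graph of finitely generated free groups with cyclic edge groups is hyperbolic, then it is weakly $HS$-stable.
\end{theorem*}

We do not claim stability for almost representations with other limiting characters. The proofs use the regular character in an essential way, see Section 8.1.

The plan is to make the edge groups finite. We perturb the approximation by $O(1/N)$ so that the generators of the edge groups have order $N$, at the price of errors of small rank. Such errors can be removed at a cost polynomial in $N$, so they must be smaller than a large power of $1/N$. This precision comes from a vanishing theorem for cohomology with coefficients in $L^p(L(G))$ (Sections 4 and 5). The remaining spectra are matched in Section 6. The passage from the norm to the rank is a general fact, proved by minimizing a concave function of the eigenvalues of the relators.

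\begin{theorem*}[Theorem~\ref{rankthm}]
If a finite presentation of $G$ has no second $\ell^2$-homology, then every hyperlinear approximation of $G$ is close to unitaries that satisfy the relations exactly on subspaces of relative dimension tending to $1$.
\end{theorem*}

Several ideas have precedents. The dimension count in Section 3 is that of the Barvinok-Pataki bound in semidefinite programming \cite{Ba,Pa}. In Section 4 we use Powers averaging \cite{Po}, and the cocycles constructed there are an algebraic relative of the theorem of Carrasco and Mackay \cite{CM} on conformal dimension under two-ended splittings. Monomial matrices and cohomology of finite covers were used to prescribe the eigenvalues of a word, approximately, by Schneider and Thom \cite{ST}.

\section{Preliminaries}

\subsection{Weak stability}

For $a\in M_d(\mathbb C)$ we write $\tr a$ for the normalized trace, $\rk a=\rank(a)/d$ and $\|a\|_q=(\tr|a|^q)^{1/q}$. Representations are unitary and, apart from the regular representation $\lambda$, finite-dimensional. We write $f\preceq g$ if $f\le Cg$, where $C$ depends only on the groups, words and auxiliary integers that have been fixed. It never depends on the dimension or on the parameter $N$.

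\begin{definition}
A hyperlinear approximation of $G$ is a sequence of maps $\varphi_n\colon G\to U(d_n)$ such that $\|\varphi_n(g)\varphi_n(h)-\varphi_n(gh)\|_2\to0$ for all $g,h$ and $\tr\varphi_n(g)\to0$ for all $g\ne1$. The group $G$ is weakly flexibly $HS$-stable if for each such sequence there are representations $\psi_n\colon G\to U(D_n)$ with $D_n\ge d_n$, $D_n/d_n\to1$ and
$$\|(\varphi_n(g)\oplus1)-\psi_n(g)\|_2\to0\quad\text{for all }g\in G.$$
It is weakly $HS$-stable if one can take $D_n=d_n$.
\end{definition}

Our groups are infinite and finitely generated, so $d_n\to\infty$. Let $\omega$ be a free ultrafilter and let $\cM=\prod_\omega M_{d_n}(\mathbb C)$ be the tracial ultraproduct. A hyperlinear approximation gives a trace-preserving embedding $\pi\colon L(G)\to\cM$. To prove stability it suffices, for every $\omega$ and $\varepsilon>0$, to find $\psi_n$ for $\omega$-almost all $n$ with error at most $\varepsilon$ on the generators and in the ratio $D_n/d_n$.

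By asymptotic freeness \cite{Vo}, a hyperlinear approximation of $G$ extends to one of $G*F_r$ by means of random unitaries. Hence both stability properties pass from $G*F_r$ to $G$.

\subsection{Towers}

\begin{definition}
A tower is a group $G=G_h$ with a chain $G_0\le\dots\le G_h$ of the following form. First, $G_0=A_1*\dots*A_k*F$, where the $A_j$ are free abelian of finite rank at least $2$ and $F$ is free of finite rank. Next,
$$G_i=\langle G_{i-1},t_i\mid t_iu_it_i^{-1}=v_i\rangle,$$
where $u_i,v_i\ne1$, the subgroup $\langle u_i\rangle$ is maximal abelian in $G_{i-1}$, and $v_i$ is not conjugate in $G_{i-1}$ into $\langle u_i\rangle$.
\end{definition}

We put $\Phi=G_0*F(t_1,\dots,t_h)$, lift $u_i,v_i$ to $G_0*F(t_1,\dots,t_{i-1})$ and put $r_i=t_iu_it_i^{-1}v_i^{-1}\in\Phi$. The last step is written as $G=\langle H,t\mid tut^{-1}=v\rangle$, with relator $r$. The words \emph{elliptic} and \emph{hyperbolic} for elements refer to its Bass-Serre tree. If $h=0$, we use instead a tree with trivial edge stabilizers whose non-trivial vertex stabilizers are the conjugates of the $A_j$.

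A \emph{family} is a finite set of pairwise non-conjugate maximal abelian subgroups. It is \emph{complete} if it contains $A_1,\dots,A_k$.

\begin{lemma}\label{structure}
Let $G$ be a tower.
\begin{enumerate}
\item $G$ is torsion-free and hyperbolic relative to every complete family. The centralizer of a non-trivial element is abelian and malnormal, and it is cyclic or conjugate to some $A_j$.
\item If $h\ge1$, every maximal abelian subgroup of $G$ is either generated by a hyperbolic element, or conjugate to a maximal abelian subgroup of $H$ which is not $H$-conjugate to $\langle u\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
Towers are torsion-free. Peripheral families are malnormal, cyclic peripheral subgroups can be dropped \cite{Os1}, and the maximal elementary subgroup of a loxodromic element can be added \cite{Os2}. So (1) follows once $G$ is hyperbolic relative to the $A_j$, which is clear for $G_0$.

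Assume (1) for $H$, and let $P\le H$ be maximal abelian and not conjugate to $\langle u\rangle$. Take a complete family in $H$ containing $\langle u\rangle$ and conjugates of $P$ and $C_H(v)$. By Corollary 1.4 of \cite{Os3}, $G$ is hyperbolic relative to this family with $\langle u\rangle$ removed. This gives (1) for $G$ and shows that $P$ is maximal abelian in $G$. Since $u$ is conjugate to $v$, every non-trivial elliptic element is conjugate into such a $P$. A maximal abelian subgroup with no such element is cyclic by (1).
\end{proof}

We need the following special case of Theorem 1.1 of Mart\'inez-Pedroza \cite{MP}. Relative quasiconvexity and parabolicity refer to a fixed complete family. Parabolic subgroups are relatively quasiconvex.

\begin{lemma}\label{comb}
Let $Q\le G$ be relatively quasiconvex and let $\gamma\ne1$ be parabolic with $Q\cap C_G(\gamma)=1$. For all large $M$ the subgroup $\langle Q,\gamma^M\rangle$ is relatively quasiconvex and is the free product $Q*\langle\gamma^M\rangle$. Each of its parabolic elements is conjugate, inside it, into one of the two factors.
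\end{lemma}

\subsection{Virtual retractions}

We say that $G$ has \emph{virtual retractions} if for every finitely generated $Q\le G$ some finite index subgroup $G'\le G$ retracts onto $Q\cap G'$. This property passes to finitely generated subgroups.

\begin{lemma}\label{vr}
Let $G$ be torsion-free with virtual retractions, and let $Q\le G$ be finitely generated. Then $Q$ is separable. Every representation $\eta$ of $Q$ is contained in the restriction of a representation $\sigma$ of $G$ with $\dim\sigma\preceq\dim\eta$.
\end{lemma}

\begin{proof}
Retractions onto cyclic subgroups show that $G$ is residually finite. Retracts of residually finite groups are closed in the profinite topology, so $Q\cap G'$ and $Q$ are closed. Let $\sigma$ be induced from the composition of $\eta$ with the retraction $G'\to Q\cap G'$. Its restriction to $Q$ contains the representation induced from $\eta|_{Q\cap G'}$, which contains $\eta$.
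\end{proof}

\begin{lemma}\label{reduction}
Let $G$ be a limit group or a hyperbolic group with a cyclic hierarchy. Then $G*F_r$ is a tower with virtual retractions for some $r$.
\end{lemma}

\begin{proof}
Each $G*F_r$ is a group of the same kind as $G$. Limit groups have virtual retractions by \cite{Wil}. A hyperbolic group with a cyclic hierarchy is locally quasiconvex \cite{BW} and virtually compact special \cite{Wis}, so it has virtual retractions by Sections 6 and 7 of \cite{HW}. In both cases centralizers of non-trivial elements are abelian and malnormal, and this passes to subgroups.

We show that every group in the hierarchy becomes a tower after a free product with a free group. Free products of towers are towers, and
\begin{equation}\label{amalg}
(B_1*_{u=v}B_2)*\Z\cong\langle B_1*B_2,t\mid tut^{-1}=v\rangle .
\end{equation}
So it suffices to consider $\Gamma=\langle H,t\mid tut^{-1}=v\rangle$, where $H$ is a tower and centralizers in $\Gamma$ are abelian and malnormal. If $a\in C_H(u)\setminus\langle u\rangle$ and $b\in C_H(v)\setminus\langle v\rangle$, then $tat^{-1}$ and $b$ centralize $v$ but do not commute, by Britton's lemma. Hence, exchanging $u$ and $v$ if necessary, $C_H(u)=\langle u\rangle$. Then $\Gamma$ is a tower unless $v=gu^mg^{-1}$ for some $g\in H$. In that case $g^{-1}t$ centralizes $u$ by malnormality, so $m=1$ and $\Gamma=H*_{\langle u\rangle}\Z^2$. Now $\Gamma*\Z$ is a tower by \eqref{amalg}.
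\end{proof}

\section{From the Hilbert-Schmidt norm to the rank}

Fix a finite set $X$ of unknowns, a finite set $Y$ of coefficients and words $R_1,\dots,R_m\in F(X\sqcup Y)$. For $U\in U(d)^{X\sqcup Y}$ and $\xi\in\mathfrak u(d)^X$, let $U(\xi)$ be the tuple in which $U_x$ is replaced by $e^{\xi_x}U_x$ for $x\in X$. The derivative of $R_j(U(\tau\xi))$ at $\tau=0$ is $(D_U\xi)_jR_j(U)$, where
$$D_U\colon\mathfrak u(d)^X\to\mathfrak u(d)^m,\qquad (D_U\xi)_j=\sum_{x\in X}\Ad_U\Big(\frac{\partial R_j}{\partial x}\Big)\xi_x .$$
Here $\partial/\partial x$ is the Fox derivative and $\Ad_U$ is the linear extension of $g\mapsto\Ad g(U)$.

\begin{prop}\label{rankprop}
Let $0<\sigma\le1$. Assume that $\|R_j(U)-1\|_2\le\delta$ for all $j$ and that $D_UD_U^*$ has at most $\kappa d^2$ eigenvalues below $\sigma^2$. Then there is a tuple $V$, with $V_y=U_y$ for $y\in Y$, such that
$$\|V_x-U_x\|_2\preceq\sqrt\delta\quad(x\in X),\qquad \rk(R_j(V)-1)\preceq\sqrt\kappa+\frac{\sqrt\delta}{\sigma}\quad(1\le j\le m).$$
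\end{prop}

\begin{proof}
Put $s=c\sigma^2$ for a small constant $c\le1$ chosen below. Define a $1$-Lipschitz function on the circle by
$$f(\theta)=|\theta|-\frac{\theta^2}{2s}\ \text{ for }|\theta|\le s,\qquad f(\theta)=\frac s2\ \text{ for }s\le|\theta|\le\pi .$$
For a unitary $W$ with eigenvalues $e^{i\theta_k}$ put $\Psi(W)=\frac1d\sum_kf(\theta_k)$. Then
\begin{equation}\label{lip}
|\Psi(W)-\Psi(W')|\le\tfrac\pi2\|W-W'\|_1 .
\end{equation}
Indeed, write $W'=e^LW$ with $\|L\|_1\le\frac\pi2\|W-W'\|_1$. Along the path $e^{\tau L}W$ the eigenvalues and an orthonormal eigenbasis can be chosen analytic. The numbers $i\theta_k'$ are the diagonal entries of $L$ in this basis, so $\frac1d\sum|\theta_k'|\le\|L\|_1$.

Among the tuples with $V_y=U_y$ for $y\in Y$, choose one that minimizes
$$J(V)=\sum_{x\in X}\|V_x-U_x\|_2^2+\sum_j\Psi(R_j(V)).$$
Then $J(V)\le J(U)\preceq\delta$, which gives the first inequality.

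The entries of $D_V-D_U$ are sums of boundedly many operators $\Ad W-\Ad W'$ with $\|W-W'\|_2\preceq\sqrt\delta$. So the sum of the squares of its singular values is $\preceq\delta d^2$. By the min-max principle, $D_VD_V^*$ has at most $\kappa'd^2$ eigenvalues below $\sigma^2/4$, where $\kappa'\preceq\kappa+\delta/\sigma^2$. Let $\mathcal L$ be the sum of its other eigenspaces. Each $\zeta\in\mathcal L$ equals $D_V\xi$ for some $\xi$ with $\|\xi\|_2\le2\|\zeta\|_2/\sigma$.

Fix $j$ and write $R_j(V)=e^{i\Theta}$ with $-\pi<\Theta\le\pi$. Let $E$ be the spectral subspace of $\Theta$ for the interval $(0,s)$. We claim that $(\dim E)^2\le\kappa'd^2$. For a Hermitian $\Delta$ supported on $E$, let $\zeta(\Delta)\in\mathfrak u(d)^m$ have $j$-th entry
$$\frac{d}{d\tau}\Big|_{\tau=0}e^{i(\Theta+\tau\Delta)}e^{-i\Theta}=\int_0^1e^{ia\Theta}\,i\Delta\, e^{-ia\Theta}\,da$$
and all other entries zero. This is a linear map on a real space of dimension $(\dim E)^2$. If the claim fails, there is $\Delta$ with $\|\Delta\|_2=1$ and $\zeta(\Delta)\in\mathcal L$. Write $\zeta(\Delta)=D_V\xi$ with $\|\xi\|_2\le2/\sigma$.

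The curves $R_j(V(\tau\xi))$ and $e^{i(\Theta+\tau\Delta)}$ agree to first order, and for $l\ne j$ the curve $R_l(V(\tau\xi))$ is constant to first order. By H\"older's inequality the second derivatives of all these curves have $1$-norm $\preceq\sigma^{-2}$. The second derivative of the first sum in $J$ obeys the same bound. For small $\tau$ the spectrum of $\Theta\pm\tau\Delta$ on $E$ stays in $(0,s)$, where $f$ is quadratic. Therefore
$$\Psi(e^{i(\Theta+\tau\Delta)})+\Psi(e^{i(\Theta-\tau\Delta)})-2\Psi(e^{i\Theta})=-\tau^2/s .$$
Together with \eqref{lip} this gives
$$J(V(\tau\xi))+J(V(-\tau\xi))-2J(V)\le\tau^2(C\sigma^{-2}-s^{-1}),$$
where $C$ depends only on the words. For $c<1/C$ this contradicts minimality, and the claim follows.

The same argument applies to $(-s,0)$. The proportion of eigenvalues with $|\theta|\ge s$ is at most $2J(V)/s\preceq\delta/\sigma^2$. Hence $\rk(R_j(V)-1)\preceq\sqrt{\kappa'}+\delta/\sigma^2$. Since $\rk\le1$, the second inequality follows.
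\end{proof}

Suppose that a homomorphism $F(X\sqcup Y)\to G$ is given and that $U_n$ is the tuple of values of a hyperlinear approximation on the letters. Let $D$ be the image of the matrix $(\partial R_j/\partial x)_{j,x\in X}$ over $\Z G$. The normalized trace of $\Ad W$ on $\mathfrak u(d)$ is $|\tr W|^2$. Comparing moments, we see that
\begin{equation}\label{moments}
\text{the spectral distribution of }D_{U_n}D_{U_n}^*\text{ tends to that of }\lambda(D)\lambda(D)^* .
\end{equation}
When $Y$ is empty and $G=\langle X\mid R_1,\dots,R_m\rangle$, the kernel of $\lambda(D)^*$ is the second $\ell^2$-homology of the presentation complex.

\begin{theorem}\label{rankthm}
Assume that the complex of $G=\langle X\mid R_1,\dots,R_m\rangle$ has zero second $\ell^2$-homology. For every hyperlinear approximation $\varphi_n$ there are $V_n\in U(d_n)^X$ such that $\|(V_n)_x-\varphi_n(x)\|_2\to0$ and $\rk(R_j(V_n)-1)\to0$ for all $x$ and $j$.
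\end{theorem}

\begin{proof}
The limiting distribution in \eqref{moments} has no atom at $0$. Apply Proposition~\ref{rankprop} with $\sigma=\sigma_n$ tending to $0$ slowly enough.
\end{proof}

\section{Cocycles on towers}

\subsection{Averaging norms}

For $g\in G$ put $\av_k(g)=\frac1k(1+g+\dots+g^{k-1})\in\R G$.

\begin{definition}
A submultiplicative norm on $\R G$ is an averaging norm if $\|\lambda(a)\|\le\|a\|\le\|a\|_{\ell^1}$ for all $a$, and $\|\av_k(g)\av_k(g')\|\to0$ as $k\to\infty$ whenever $g$ and $g'$ do not commute.
\end{definition}

Let $B_q$ be the real space of skew-adjoint elements of trace zero in the noncommutative space $L^q(L(G))$. The group acts on it by conjugation.

\begin{lemma}\label{norm}
Let $G$ be a tower and $2\le p<\infty$. Then $\|a\|=\max\big(\|\lambda(a)\|,\ \sup_{2\le q\le p}\|\Ad a\|_{B_q\to B_q}\big)$ is an averaging norm.
\end{lemma}

\begin{proof}
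Let $g,g'$ not commute and put $a_k=\av_k(g)\av_k(g')$. By Lemma~\ref{comb}, $g$ and some power $b=g'^M$ freely generate a free group. Let $Z$ be the set of its reduced words that begin with $g^{\pm1}$. The sets $g^iZ^c$ are pairwise disjoint, and so are the sets $b^iZ$. Hence on $\ell^2$ of this free group, and so on $\ell^2(G)$,
$$\|\av_k(g)\av_l(b)\|\le\|\av_k(g)1_{Z^c}\|+\|1_Z\av_l(b)\|\le k^{-1/2}+l^{-1/2}.$$
For $l=\lfloor k/M\rfloor$ we have $\|\av_k(g')-\av_l(b)\av_M(g')\|_{\ell^1}\le2M/k$. Thus $\|\lambda(a_k)\|\to0$.

The conjugation action on $G\setminus\{1\}$ has abelian stabilizers, so the representation on $\ell^2(G\setminus\{1\})$ is weakly contained in $\lambda$. The map $x\mapsto\Ad(a_k)(x-\tr x)$ therefore has norm at most $\|\lambda(a_k)\|$ on $L^2$, and it has norm at most $2$ on $L^\infty$. By interpolation its norm on $L^q$ is at most $2\|\lambda(a_k)\|^{2/p}$ for $2\le q\le p$. The other requirements are clear.
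\end{proof}

\subsection{Prescribing the values of a cocycle}

Let $\A$ be the completion of $\R G$ in an averaging norm, and let $B$ be a left $\A$-module. A cocycle $c(gg')=c(g)+gc(g')$ on $G$ or on $\Phi$ is called \emph{relative} if it is a coboundary on each $A_j$. Recall that $c$ is a coboundary on $\langle w\rangle$ if and only if $c(w)\in(1-w)B$.

\begin{prop}\label{cocycles}
Let $G$ be a tower.
\begin{enumerate}
\item For all $b_1,\dots,b_h\in B$ there is a relative cocycle $c\colon\Phi\to B$ with $c(r_i)=b_i$.
\item For every family of cyclic subgroups $\langle w_1\rangle,\dots,\langle w_m\rangle$ and all $b_1,\dots,b_m\in B$ there is a relative cocycle $c\colon G\to B$ with $c(w_i)\in b_i+(1-w_i)B$.
\end{enumerate}
\end{prop}

\begin{proof}
An $\A$-valued cocycle can be multiplied on the right by elements of $B$, so it is enough to treat $B=\A$. We use induction on $h$. The norm restricts to an averaging norm on $\R H$, so for $h\ge1$ both statements are available for $H$ with coefficients in $\A$.

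\emph{Step 1: proof of (1).} There is nothing to prove for $h=0$. For $h\ge1$, take a relative cocycle on $G_0*F(t_1,\dots,t_{h-1})$ with the required values on $r_1,\dots,r_{h-1}$. Any extension to $\Phi$ satisfies
$$c(r)=(1-v)c(t)+tc(u)-c(v).$$
By (2) for $H$, we can add a relative cocycle of $H$ which is a coboundary on $C_H(v)$ and takes any prescribed value on $u$ modulo $(1-u)\A$. Since $t(1-u)\A=(1-v)\A$, we can then choose $c(t)$ so that $c(r)=b_h$. The added cocycle can also be required to be a coboundary on any given maximal abelian subgroup of $H$ not conjugate to $\langle u\rangle$.

\emph{Step 2: one element.} For a maximal abelian subgroup $\langle w\rangle$, let $\mu_w(a)$ be the sum of the coefficients of $a\in\R G$ on $\langle w\rangle$. Since $\langle w\rangle$ is amenable, $|\mu_w(a)|\le\|\lambda(a)\|$. So $\mu_w$ extends continuously to $\A$, and it vanishes on $(1-w)\A$. We claim that there is a relative cocycle $c\colon G\to\A$ with $\mu_w(c(w))=1$. We may conjugate or invert $w$, replacing $c$ by $cg^{-1}$ or by $-c$.

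If $h=0$, choose a vertex $o$ and a positively oriented edge $\epsilon$ on the axis of $w$. Let the coefficient of $x$ in $c(g)$ be the signed number of times that $[o,go]$ crosses $x\epsilon$. This is a cocycle, it is a coboundary on vertex stabilizers, and $\mu_w(c(w))=1$.

Let $h\ge1$. If $w$ is elliptic, by Lemma~\ref{structure} we may assume that $\langle w\rangle\le H$ is not $H$-conjugate to $\langle u\rangle$. Take a relative cocycle of $H$ with $c(w)\in1+(1-w)\A$, and apply Step 1 with $b_h=0$, keeping the class of $c(w)$.

If $w$ is hyperbolic, we may assume that it is given by a cyclically reduced word beginning with $t$. Let $\epsilon$ be the edge joining $H$ to $tH$. Its stabilizer is $\langle v\rangle$. Then $\partial w/\partial t=\sum_l\pm g_l$, where the first term is $+1$ and the edges $g_l\epsilon$ form a fundamental segment of the axis. In particular, $g_lv^j\in\langle w\rangle$ only for the first term and $j=0$. Define a cocycle on $\Phi$ by $c_0(t)=\sum_{|j|\le k}v^j$ and $c_0=0$ on the other generators. Then
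$$\mu_w(c_0(w))=1,\qquad c_0(r)=v^{-k}-v^{k+1},\qquad c_0(r_i)=0\quad(i<h).$$
By (1) there is a relative cocycle $c_1$ with $c_1(r)=1$ and $c_1(r_i)=0$ for $i<h$. The cocycle $c=c_0-c_1\cdot(v^{-k}-v^{k+1})$ vanishes on the relators and descends to $G$. For each $g$ there is at most one $j$ with $gv^j\in\langle w\rangle$. By density, $\mu_w(av^j)\to0$ as $|j|\to\infty$ for every $a\in\A$. So $\mu_w(c(w))\ne0$ for large $k$, and we rescale.

\emph{Step 3: proof of (2).} Let $c_j$ be the cocycle from Step 2 for $w_j$. Put $a_{ij}=c_j(w_i)$ and $p_i=\av_k(w_i)$. For $g\in G$ we have $p_igp_j=\av_k(w_i)\av_k(gw_jg^{-1})g$. By malnormality this tends to $0$ as $k\to\infty$, unless $i=j$ and $g\in\langle w_i\rangle$. In the latter case $p_igp_i-p_i^2\to0$. By density and continuity of $\mu_{w_i}$,
$$E_{ij}:=p_ia_{ij}p_j-\delta_{ij}p_i^2\to0 .$$
Fix $k$ so large that the matrix $1+E$ is invertible over $\A$, and solve $(1+E)x=b$. Put $c=\sum_jc_j\cdot p_jx_j$. Since $1-p_i\in(1-w_i)\A$, modulo $(1-w_i)\A$ we have
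$$c(w_i)\equiv\sum_jp_ia_{ij}p_jx_j=p_i^2x_i+(Ex)_i\equiv x_i+(Ex)_i=b_i .$$
\end{proof}

\section{Making the edge groups finite}

Fix a tower $G$ and a complete family $\cP$. For $P\in\cP$ choose a basis $Y_P$, and regard $Y=\bigsqcup Y_P$ as a set of new letters. Let $X$ consist of a basis of $F$, the letters $t_i$ and one further letter $z_P$ for each $P\in\cP$. We map $F(X\sqcup Y)$ to $G$ by sending $z_P$ to $1$ and every other letter to the element it names.

For a word $g$ in the generators of $\Phi$, let $\tilde g$ be the result of replacing each $y\in Y_{A_j}$ by $z_{A_j}yz_{A_j}^{-1}$. For a cyclic $P\in\cP$ with $Y_P=\{y\}$, choose a word $w_P$ in the generators of $\Phi$ that represents $y$. Our words $R_j$ are
\begin{equation}\label{words}
\tilde r_i\quad(1\le i\le h),\qquad \tilde w_P\,z_Py^{-1}z_P^{-1}\quad(P=\langle y\rangle\in\cP).
\end{equation}
They are trivial in $G$. Let $D$ be their Fox matrix with respect to $X$, taken over $\Z G$.

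\begin{lemma}\label{inverse}
For every averaging norm, $D$ has a right inverse with entries in $\A$.
\end{lemma}

\begin{proof}
We show that $D$ is onto on column vectors over $\A$. Let targets $b_i,b_P\in\A$ be given. Applying first (1) and then (2) of Proposition~\ref{cocycles}, we find a relative cocycle on $\Phi$ with $c(r_i)=b_i$ and $c(w_P)=b_P+(1-w_P)\xi_{z_P}$ for some $\xi_{z_P}\in\A$. Choose $\xi_{z_{A_j}}$ with $c(a)=(1-a)\xi_{z_{A_j}}$ on $A_j$, and put $\xi_x=c(x)$ for the remaining $x\in X$. The cocycle on $F(X\sqcup Y)$ with values $\xi_x$ on $X$ and $0$ on $Y$ takes the values $b_i,b_P$ on the words \eqref{words}. This means that $D\xi=b$.
\end{proof}

Let $f_M$ be the function on the unit circle that sends a point to a nearest $M$-th root of unity.

\begin{prop}\label{rounding}
Fix positive integers $K$ and $e_y$, $y\in Y$. Let $\pi\colon L(G)\to\cM$ be a trace-preserving embedding and let $N$ be a multiple of all $e_y$. There are tuples $V=V_n\in U(d_n)^{X\sqcup Y}$ with the following properties.
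\begin{enumerate}
\item For each $P$ the matrices $V_y$, $y\in Y_P$, commute. They satisfy $V_y^{N/e_y}=1$ and represent $f_{N/e_y}(\pi(y))$ in $\cM$.
\item For every letter $x$, the element of $\cM$ represented by $V_x$ is at distance $\preceq1/N$ from $\pi(x)$ in $\|\cdot\|_2$.
\item $\lim_\omega\rk(R_j(V)-1)\preceq N^{-K}$ for all $j$.
\end{enumerate}
The implicit constants do not depend on $\pi$.
\end{prop}

\begin{proof}
Let $\ell$ bound the lengths of the $R_j$. Put $L=2K$, $q=2\ell(L+1)$ and $p=Lq$. By Lemmas~\ref{norm} and \ref{inverse}, $D$ has a right inverse $S$ which acts boundedly on $B_{q'}$ for all $2\le q'\le p$. Moreover, $\lambda(D)\lambda(D)^*\ge9\sigma^2$ for some $\sigma\in(0,1]$.

We first solve the equations to high order inside $L(G)$. Each $\lambda(y)$ is a Haar unitary, so
$$f_{N/e_y}(\lambda(y))=e^{\zeta_y/N}\lambda(y)$$
for a skew-adjoint $\zeta_y$ of trace zero and operator norm at most $\pi e_y$. With a parameter $s$, put
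$$U_y=e^{s\zeta_y}\lambda(y)\quad(y\in Y),\qquad U_x=\exp\Big(\sum_{k=1}^Ls^k\xi^{(k)}_x\Big)\lambda(x)\quad(x\in X).$$
As $R_j$ is trivial in $G$, the element $R_j(U)$ is a product of at most $\ell$ exponentials. Their exponents are, up to sign, $G$-conjugates of the exponents above.

Treat $s$ as a formal variable, with coefficients in the algebra of operators affiliated with $L(G)$. By the Baker-Campbell-Hausdorff formula, the coefficient of $s^k$ in $(\log R_j(U))_j$ is $D\xi^{(k)}+\beta^{(k)}$. Here $\beta^{(k)}$ is a fixed real Lie polynomial of weight $k$ in conjugates of the $\zeta_y$, which have weight $1$, and of the $\xi^{(i)}$ with $i<k$, which have weight $i$. Assume that $\|\xi^{(i)}\|_{p/i}\preceq1$ for $i<k$. By H\"older's inequality $\|\beta^{(k)}\|_{p/k}\preceq1$. Its entries are skew-adjoint and have trace zero, being combinations of commutators if $k\ge2$ and of conjugates of the $\zeta_y$ if $k=1$. So we can put $\xi^{(k)}=-S\beta^{(k)}$, and then $\|\xi^{(k)}\|_{p/k}\preceq1$. In this way we get $R_j(U)\equiv1$ modulo $s^{L+1}$.

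Now take $s=1/N$. Every exponent $\eta$ is skew-adjoint with $\|\eta\|_q\preceq s$. By functional calculus, $e^\eta$ differs from its Taylor polynomial of degree $L$ by at most $\|\eta\|_q^{L+1}$ in $\|\cdot\|_{2\ell}$. The product of these Taylor polynomials is a polynomial in $s$ with coefficients bounded in $L^2$, and those of degrees $1,\dots,L$ vanish. So we have unitaries in $L(G)$ with
\begin{equation}\label{highorder}
\|R_j(U)-1\|_2\preceq N^{-2K},\qquad\|U_x-\lambda(x)\|_q\preceq1/N\quad(x\in X\sqcup Y).
\end{equation}

Lift $\pi(U)$ to tuples $U_n$ of unitary matrices. For each $P$, the elements $U_y$ with $y\in Y_P$ are combinations of one finite partition of unity. Lifting this partition, we arrange (1). Let $U_n^0$ be unitary lifts of the elements $\pi(x)$. By \eqref{moments}, the proportion of eigenvalues of $D_{U_n^0}D_{U_n^0}^*$ below $4\sigma^2$ tends to $0$ along $\omega$.

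The complexification of $\Ad W$ is $W\otimes\overline W$, and $\|W\otimes\overline W-W'\otimes\overline{W'}\|_q\le2\|W-W'\|_q$. By \eqref{highorder}, the normalized Schatten $q$-norm of $D_{U_n}-D_{U_n^0}$ is therefore $\preceq1/N$ in the limit. So the proportion of its singular values above $\sigma$ is $\preceq N^{-q}$. For $\omega$-almost all $n$, Proposition~\ref{rankprop} now applies to $U_n$ with $\kappa\preceq N^{-2K}$ and $\delta\preceq N^{-2K}$. It gives the required $V_n$.
\end{proof}

\section{Matching the spectra}

\subsection{Restrictions of virtual representations}

Let $\Lambda(G)$ be the representation ring. If $\eta=\eta^+-\eta^-$ and $\eta^\pm$ have no common constituent, put $\|\eta\|=\dim\eta^++\dim\eta^-$. Let $\Lambda_0(G)$ consist of the elements of dimension zero and trivial determinant. We identify a character of $\langle w\rangle$ with its value on $w$.

\begin{prop}\label{restrictions}
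Let $G$ be a tower with virtual retractions and let $P_1,\dots,P_m$ be a family. For all $\theta_j\in\Lambda_0(P_j)$ there is $\eta\in\Lambda(G)$ with $\eta|_{P_j}=\theta_j$ and $\|\eta\|\preceq\sum_j\|\theta_j\|$.
\end{prop}

The main case rests on the following construction.

\begin{lemma}\label{threepoints}
In this setting assume that $P_1=\langle w\rangle$ with $w$ hyperbolic. There is a finite $G$-set $\Omega$ with three distinct $w$-fixed points $o_0,o_1,o_2$ and the following property. For every $s=\sum s_io_i\in\R\Omega$ with $\sum s_i=0$, some cocycle $c\colon G\to\R\Omega$ satisfies $c(w)\in s+(1-w)\R\Omega$ and is a coboundary on $P_2,\dots,P_m$.
\end{lemma}

\begin{proof}
Choose a positively oriented edge $\epsilon$ on the axis of $w$, with stabilizer $\langle a\rangle$. Work with a complete family that contains conjugates of all $P_j$ and, if $a\ne1$, of $C_G(a)$.

We first find a positive power $a'$ of $a$ such that $Q_1=\langle w,a'\rangle$ satisfies
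\begin{equation}\label{axis}
x\in Q_1\text{ and }x\epsilon\text{ lies on the axis of }w\quad\Longrightarrow\quad x\in\langle w\rangle\langle a'\rangle .
\end{equation}
This is clear if $a=1$. Otherwise Lemma~\ref{comb} gives a free product $Q_0=\langle w\rangle*\langle a_0\rangle$ with $a_0$ a power of $a$, and then $Q_0\cap\langle a\rangle=\langle a_0\rangle$. The elements of $Q_0$ that take $\epsilon$ to the axis form finitely many double cosets $\langle w\rangle x\langle a_0\rangle$. In each non-trivial one, all normal forms contain a fixed syllable $a_0^i$ with $i\ne0$. Hence $a'=a_0^M$ works for large $M$.

For a vertex $o$ define a cocycle $b\colon G\to\R[G/\langle a'\rangle]$ as follows: the coefficient of $x\langle a'\rangle$ in $b(g)$ is the signed number of times that $[o,go]$ crosses $x\epsilon$. Changing $o$ changes $b$ by a coboundary. So $b$ is a coboundary on each $P_j$ that fixes a vertex. Every other $P_j$ is generated by a hyperbolic element $w_j$, where $w_1=w$. Taking $o$ on the axis of $w_j$, we write $b(w_j)$ as a finite sum of terms $\pm x\langle a'\rangle$. For $j=1$ let the segment $[o,wo]$ start with $\epsilon$. By \eqref{axis}, the only term of $b(w)$ with $x\in Q_1$ is $+\langle a'\rangle$. Call all the other terms, for all $j$, \emph{extra}.

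For each extra term in turn put $\gamma=x^{-1}w_jx$. Starting from $Q=Q_1$, if $Q\cap\langle\gamma\rangle=1$ we replace $Q$ by $Q*\langle\gamma^M\rangle$, using Lemma~\ref{comb}. An element outside $Q$ stays outside once $M$ is replaced by a large multiple. So we can keep $x\notin Q$ for all extra terms with $j=1$. In the end
$$Q=\langle w\rangle*\langle a'\rangle*\langle\gamma_1^{M_1}\rangle*\dots*\langle\gamma_l^{M_l}\rangle,$$
and each parabolic element of $Q$ is $Q$-conjugate into a factor. Define $\chi\colon Q\to\Z/3$ to be $0$ on $w$ and $a'$, and $1$ on each $\gamma_i^{M_i}$.

For an extra term, a non-trivial element of $Q\cap\langle\gamma\rangle$ is $Q$-conjugate into a factor. This factor is not $\langle a'\rangle$, which is elliptic. It is not $\langle w\rangle$, since by malnormality this would force $j=1$ and $x\in Q$. So a $Q$-conjugate of some $\gamma_i^{M_i}$ commutes with a non-trivial power of $\gamma$, and hence lies in $\langle\gamma\rangle$. We conclude that $\chi$ maps $Q\cap\langle\gamma\rangle$ onto $\Z/3$.

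The group $\ker\chi$ is separable by Lemma~\ref{vr}. So there is a finite $G$-set $\Omega$ containing points $o_0,o_1,o_2$ which $Q$ permutes through $\chi$. Let $c$ be the image of $b$ under the $G$-map $x\langle a'\rangle\mapsto xs$. For an extra term the three points $xo_i$ lie in one $w_j$-orbit, so $xs\in(1-w_j)\R\Omega$. Only the term $s$ in $c(w)$ remains.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{restrictions}]
First let $P_1=\langle w\rangle$ with $w$ hyperbolic, and let $\theta_j=0$ for $j\ge2$. For $s$ and $c$ as in Lemma~\ref{threepoints}, let $\eta_s(g)$ be the permutation matrix of $g$ on $\Omega$, multiplied on the left by the diagonal matrix $e^{ic(g)}$. This is a representation. Let $\eta_0$ be the permutation representation. Cohomologous cocycles give equivalent representations, so $\eta_s-\eta_0$ restricts to $0$ on $P_2,\dots,P_m$ and to $e^{is_0}+e^{is_1}+e^{is_2}-3$ on $P_1$. For characters $\alpha,\beta$ of $P_1$ we have in $\Lambda(P_1)$
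$$(\alpha-1)(\beta-1)=\big(\alpha\beta+(\alpha\beta)^{-1}+1-3\big)-\big(\alpha+\beta+(\alpha\beta)^{-1}-3\big),$$
so this element is realized with $\|\eta\|\le2|\Omega|$. Repeated use of $\alpha+\beta=\alpha\beta+1-(\alpha-1)(\beta-1)$ writes $\theta_1$ as a sum of at most $\|\theta_1\|$ terms $\pm(\alpha-1)(\beta-1)$. This settles the first case.

It now suffices to find $\eta\in\Lambda_0(G)$, of the required size, with the correct restrictions to those $P_j$ that fix a vertex. Indeed, its restrictions to the other $P_j$ lie in $\Lambda_0(P_j)$, and they can be corrected one at a time by the first case.

We use induction on $h$. If $h=0$, the $P_j$ that fix a vertex are conjugates of abelian free factors, and we add up the pullbacks of the $\theta_j$ under the retractions onto these factors.

If $h\ge1$, conjugate these $P_j$ into $H$ as in Lemma~\ref{structure}. We may assume that $C_H(v)$ is among them, adding it with the element $0$ if none is $H$-conjugate to it. Add also $\langle u\rangle$, and prescribe on it the element obtained from $C_H(v)$ by restricting to $\langle v\rangle$ and identifying $u$ with $v$. By induction this data is realized by some $\eta^+-\eta^-\in\Lambda(H)$ of the required size. By Lemma~\ref{vr} there is a representation $\sigma$ of $G$ with $\sigma|_H=\eta^-\oplus\nu$ and $\dim\sigma\preceq\dim\eta^-$. In $\eta^+\oplus\nu$ the elements $u$ and $v$ have the same spectrum, so this representation extends to a representation $\sigma'$ of $G$. Then $\eta'=\sigma'-\sigma$ restricts to $\eta^+-\eta^-$ and has dimension zero. The character $\det\eta'$ is trivial on the $P_j$ under consideration, so $\eta=\eta'-(\det\eta'-1)$ is as required.
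\end{proof}

\begin{cor}\label{matching}
Let $G=\langle H,t\mid tut^{-1}=v\rangle$ be a tower with virtual retractions. Let $\rho$ be a representation of $H$ such that the spectra of $\rho(u)$ and $\rho(v)$ coincide after $b\ge1$ eigenvalues are removed from each. There is a representation $\eta$ of $H$ with $\dim\eta\preceq b$ such that $u$ and $v$ have the same spectrum in $\rho\oplus\eta$.
\end{cor}

\begin{proof}
For $\eta\in\Lambda(H)$ let $\partial\eta\in\Lambda(\Z)$ be the difference of its restrictions to $\langle u\rangle$ and $\langle v\rangle$. Then $\partial(\rho-\det\rho)$ lies in $\Lambda_0(\Z)$ and has norm at most $2b+2$. Apply Proposition~\ref{restrictions} in $H$ to the family $\langle u\rangle,C_H(v)$. We obtain $\eta^+-\eta^-$ of norm $\preceq b$ with $\partial(\rho+\eta^+-\eta^-)=0$. Choose $\sigma$ with $\sigma|_H=\eta^-\oplus\nu$ as in Lemma~\ref{vr}. Since $\partial(\sigma|_H)=0$, we can take $\eta=\eta^+\oplus\nu$.
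\end{proof}

\subsection{Removing errors of small rank}

\begin{prop}\label{repair}
Let $G$ be a tower with virtual retractions, let $\rho\colon\Phi\to U(d)$ be a representation and let $N,b\ge1$. Assume that $\rank(\rho(r_i)-1)\le b$ and $\rank(\rho(v_i)^N-1)\le b$ for all $i$. There is a representation $\psi\colon G\to U(D)$ such that, for all generators $x$,
$$0\le D-d\preceq N^{2h}b,\qquad\rank\big(\psi(x)-(\rho(x)\oplus1)\big)\preceq N^{2h}b .$$
\end{prop}

\begin{proof}
We correct the relators in order. Suppose that $\rho$ kills $r_1,\dots,r_{i-1}$, so that it gives a representation of $G_{i-1}$. Put $W=\rho(t_iu_it_i^{-1})$, $W'=\rho(v_i)$ and
$$E=\{\xi: W'^N\xi=\xi,\ (W-W')W'^k\xi=0\text{ for }0\le k<N\}.$$
This subspace is $W'$-invariant, it has codimension at most $(N+1)b$, and $W=W'$ on it. By Corollary~\ref{matching} we can add a representation of $G_{i-1}$ of dimension $\preceq Nb$ so that $W$ and $W'$ get the same spectrum. We let $t_i,\dots,t_h$ act trivially on the new summand. The restrictions of $W$ and $W'$ to $E^\perp$ are now conjugate. So $zWz^{-1}=W'$ for a unitary $z$ which is the identity on $E$. Replace $\rho(t_i)$ by $z\rho(t_i)$.

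Now $r_1,\dots,r_i$ are killed, and each generator has changed by rank $\preceq Nb$. The assumptions therefore hold again with $CN^2b$ in place of $b$. After $h$ steps we are done.
\end{proof}

\section{Stability results}

\begin{theorem}\label{main}
Every tower with virtual retractions is weakly flexibly $HS$-stable. So are all limit groups and all hyperbolic groups with a cyclic hierarchy.
\end{theorem}

\begin{proof}
By Lemma~\ref{reduction} and Section 2.1, it suffices to prove the first statement. Fix a hyperlinear approximation, an ultrafilter $\omega$ and the corresponding embedding $\pi$. Take a complete family $\cP$ containing a conjugate of each $C_G(v_i)$. Apply Proposition~\ref{rounding} with $K=2h+2$ and all $e_y=1$. Since the $V_y$ with $y\in Y_{A_j}$ commute, $\rho(g)=\tilde g(V)$ is a representation of $\Phi$. For $\omega$-almost all $n$ it is at distance $\preceq1/N$ from $\varphi_n$ on the generators, and $\rk(\rho(r_i)-1)\preceq N^{-K}$.

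Modulo a fixed product of conjugates of the $r_j^{\pm1}$, each $v_i$ is conjugate in $\Phi$ to an element of some $A_j$ or to a power of some $w_P$. Hence $\rho(v_i)$ differs by normalized rank $\preceq N^{-K}$ from a unitary of order dividing $N$. So $\rk(\rho(v_i)^N-1)\preceq N^{1-K}$.

Proposition~\ref{repair} gives a representation of $G$. The relative increase in dimension and the normalized rank of the change are both $\preceq N^{2h+1-K}=1/N$. Its distance from $\varphi_n\oplus1$ on the generators is thus $\preceq N^{-1/2}$. Since $N$ is arbitrary, the theorem follows.
\end{proof}

For free vertex groups we can make room for the new summand in advance.

\begin{theorem}\label{strict}
Let $G$ be the fundamental group of a finite graph of finitely generated free groups with cyclic edge groups. If $G$ is hyperbolic, then it is weakly $HS$-stable.
\end{theorem}

\begin{proof}
By \eqref{amalg} and Section 2.1, we may assume that $G=\langle F,t_1,\dots,t_h\mid t_iu_it_i^{-1}=v_i\rangle$ with $u_i,v_i\in F\setminus\{1\}$. Since $G$ contains no $\Z^2$, the proof of Lemma~\ref{reduction} shows that this is a tower with virtual retractions, once some $u_i$ and $v_i$ are exchanged. Multiplying the $t_i$ by elements of $F$, we may assume that all $u_i,v_i$ are powers of elements of a set $Y\subset F$ such that the subgroups $\langle y\rangle$ form a family in $F$.

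For $g\ne1$ put $e_g=[C_G(g):\langle g\rangle]$. This is finite and invariant under conjugation, and $e_{g^a}=|a|e_g$. Let $N$ be a large multiple of all $e_y$ and $e_{u_i}$, and put $\theta=N^{-12}$. Let $\pi\colon L(G)\to\cM$ come from a hyperlinear approximation.

\emph{Step 1: a smaller dimension.} By \cite{Vo} there is a projection $p\in\cM$ of trace $1-\theta$ which is free from $\pi(F)$. For $x$ in a basis of $F$, the elements $p\pi(x)p$ are $*$-free in $p\cM p$ (Lecture 14 of \cite{NS}). They are injective on the range of $p$, since the free projections $p$ and $\pi(x)^*(1-p)\pi(x)$ have traces adding up to $1$. Their $*$-distributions are invariant under multiplication by scalars of modulus one. So their polar parts are free Haar unitaries. We obtain a trace-preserving embedding
$$\pi'\colon L(F)\to p\cM p=\prod\nolimits_\omega M_{d_n'}(\mathbb C),\qquad\lim\nolimits_\omega d_n'/d_n=1-\theta,$$
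with $\|\pi'(x)-\pi(x)\|_2\preceq\sqrt\theta$. Choose also unitaries $T_i\in p\cM p$ with $\|T_i-\pi(t_i)\|_2\preceq\sqrt\theta$.

Apply Proposition~\ref{rounding} to $F$ and $\pi'$, with the integers $e_y$ and $K=2h+14$. We get representations $\rho\colon F\to U(d_n')$ and unitaries $Z_y,V_y$. For $\omega$-almost all $n$,
$$\|Z_y-1\|_2\preceq1/N,\qquad\rk\big(\rho(y)-Z_yV_yZ_y^{-1}\big)\preceq N^{-K}.$$

\emph{Step 2: the stable letters.} Fix $i$, write $u_i=y^a$ and $v_i=y'^{\,b}$, and put $M=N/e_{u_i}=N/e_{v_i}$. We have $f_{N/e_y}(z)^a=f_M(z^a)$ for almost all $z$. Hence $W=V_y^a$ and $W'=V_{y'}^b$ have order dividing $M$ and represent $f_M(\pi'(u_i))$ and $f_M(\pi'(v_i))$. Their eigenvalues are asymptotically equidistributed among the $M$-th roots of unity. Changing $W'$ by normalized rank tending to $0$ along $\omega$, we make it conjugate to $W$.

Outside a set of measure $\beta$, the function $f_M$ agrees with a function bounded by $1$ and with Lipschitz constant $\preceq1/\beta$. Lipschitz functions of unitaries are Lipschitz for $\|\cdot\|_2$. The Haar unitaries $T_i\pi'(u_i)T_i^*$ and $\pi'(v_i)$ are at distance $\preceq\sqrt\theta$. Taking $\beta=\theta^{1/3}$ and a unitary lift $T$ of $T_i$, we get for $\omega$-almost all $n$
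$$\|TW-W'T\|_2\preceq\sqrt\beta+\sqrt\theta/\beta\preceq N^{-2}.$$
We now use the conjugator argument of \cite{GS}, keeping track of the constant. The contraction $S=\frac1M\sum_{k<M}W'^kTW^{-k}$ satisfies $SW=W'S$ and $\|S-T\|_2\preceq1/N$. Since $W$ and $W'$ are conjugate, $S=T'|S|$ for a unitary $T'$ with $T'W=W'T'$. Moreover,
$$\|T'-S\|_2\le\|1-S^*S\|_2\le2\|S-T\|_2 .$$
Put $\rho(t_i)=Z_{y'}T'Z_y^{-1}$.

\emph{Step 3: the correction.} We have a representation $\rho$ of $\Phi$ of dimension $d_n'$ such that $\rho\oplus1$ is at distance $\preceq1/N$ from $\varphi_n$ on the generators. It satisfies $\rk(\rho(r_i)-1)\preceq N^{-K}$ and $\rk(\rho(v_i)^N-1)\preceq N^{1-K}$. Proposition~\ref{repair} turns it into a representation of $G$. The rank of the change and the increase in dimension are $\preceq N^{-13}d_n$. For large $N$ this is less than $d_n-d_n'$, for $\omega$-almost all $n$. Adding a trivial representation, we get a representation of dimension exactly $d_n$ at distance $\preceq1/N$ from $\varphi_n$.
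\end{proof}

\section{Further remarks and observations}

\subsection{Other almost representations}

The regular character enters through Lemma~\ref{norm} and \eqref{moments}. For other characters the linearized equations can be very degenerate. At the trivial representation, for example, $D_U$ is given by the exponent sums of the words $R_j$, and it vanishes if they lie in the commutator subgroup.

Nevertheless, our results say something about an arbitrary asymptotically multiplicative sequence $\varphi_n$. Let $\sigma_n$ be representations with $\tr\sigma_n(g)\to0$ for $g\ne1$. Regular representations of finite quotients provide such a sequence, and their dimensions may grow as slowly as we like. Then $\varphi_n\otimes\sigma_n$ is a hyperlinear approximation, so Theorems~\ref{main} and \ref{strict} apply to it.

\subsection{Linear soficity}

For a unitary $W$ we have $\rk(W-1)\ge\frac14\|W-1\|_2^2$. So the tuples in Theorem~\ref{rankthm} form a linear sofic approximation in the sense of \cite{AP2}. Thus a hyperlinear group with a finite presentation without second $\ell^2$-homology is linear sofic over $\mathbb C$. The homological assumption holds, for example, for torsion-free one-relator groups \cite{DL}.

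\subsection{Open questions}

The proof of Theorem~\ref{strict} uses that a hyperlinear approximation of a free group is close to one of smaller dimension. The same property for limit groups, combined with Theorem~\ref{main}, would answer the following question.

\begin{question}
Is every limit group weakly $HS$-stable?
\end{question}

Corollary~\ref{matching} adds eigenvalues to an element but never removes them. For this reason our method does not impose a relation $w^N=1$ exactly.

\begin{question}
Are one-relator groups with torsion weakly flexibly $HS$-stable?
\end{question}

\begin{thebibliography}{99}
\small
\bibitem{AP} G. Arzhantseva, L. P\u{a}unescu, \emph{Almost commuting permutations are near commuting permutations}, J. Funct. Anal. 269 (2015).
\bibitem{AP2} G. Arzhantseva, L. P\u{a}unescu, \emph{Linear sofic groups and algebras}, Trans. Amer. Math. Soc. 369 (2017).
\bibitem{Ba} A. Barvinok, \emph{Problems of distance geometry and convex properties of quadratic maps}, Discrete Comput. Geom. 13 (1995).
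\bibitem{BL} O. Becker, A. Lubotzky, \emph{Group stability and Property (T)}, J. Funct. Anal. 278 (2020).
\bibitem{BW} H. Bigdely, D. Wise, \emph{Quasiconvexity and relatively hyperbolic groups that split}, Michigan Math. J. 62 (2013).
\bibitem{CM} M. Carrasco, J. Mackay, \emph{Conformal dimension of hyperbolic groups that split over elementary subgroups}, Invent. Math. 227 (2022).
\bibitem{DL} W. Dicks, P. Linnell, \emph{$L^2$-Betti numbers of one-relator groups}, Math. Ann. 337 (2007).
\bibitem{Do} A. Dogon, \emph{Flexible Hilbert-Schmidt stability versus hyperlinearity for property (T) groups}, arXiv:2211.10492.
\bibitem{FW} F. Fournier-Facio, R. Willett, \emph{The Local Lifting Property, Property FD, and stability of approximate representations}, arXiv:2603.18456.
\bibitem{GS} M. Gerasimova, K. Shchepin, \emph{Stability of amalgamated free products and HNN extensions}, arXiv preprint (2023).
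\bibitem{GS2} M. Gerasimova, K. Shchepin, \emph{Virtually free groups are $p$-Schatten stable}, Proc. Amer. Math. Soc. 152 (2024).
\bibitem{HS} D. Hadwin, T. Shulman, \emph{Stability of group relations under small Hilbert-Schmidt perturbations}, J. Funct. Anal. 275 (2018).
\bibitem{HW} F. Haglund, D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).
\bibitem{ISW} A. Ioana, P. Spaas, M. Wiersma, \emph{Cohomological obstructions to lifting properties for full $C^*$-algebras of property (T) groups}, Geom. Funct. Anal. 30 (2020).
\bibitem{KM} O. Kharlampovich, A. Myasnikov, \emph{Irreducible affine varieties over a free group II}, J. Algebra 200 (1998).
\bibitem{LLM} N. Lazarovich, A. Levit, Y. Minsky, \emph{Surface groups are flexibly stable}, J. Eur. Math. Soc. 27.
\bibitem{MP} E. Mart\'inez-Pedroza, \emph{Combination of quasiconvex subgroups of relatively hyperbolic groups}, Groups Geom. Dyn. 3 (2009).
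\bibitem{NS} A. Nica, R. Speicher, \emph{Lectures on the combinatorics of free probability}, Cambridge University Press, 2006.
\bibitem{Os1} D. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).
\bibitem{Os2} D. Osin, \emph{Elementary subgroups of relatively hyperbolic groups and bounded generation}, Internat. J. Algebra Comput. 16 (2006).
\bibitem{Os3} D. Osin, \emph{Relative Dehn functions of amalgamated products and HNN-extensions}, Contemp. Math. 394 (2006).
\bibitem{Pa} G. Pataki, \emph{On the rank of extreme matrices in semidefinite programs and the multiplicity of optimal eigenvalues}, Math. Oper. Res. 23 (1998).
\bibitem{Po} R. Powers, \emph{Simplicity of the $C^*$-algebra associated with the free group on two generators}, Duke Math. J. 42 (1975).
\bibitem{ST} J. Schneider, A. Thom, \emph{Word images in symmetric and classical groups of Lie type are dense}, Pacific J. Math. 311 (2021).
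\bibitem{Se} Z. Sela, \emph{Diophantine geometry over groups I: Makanin-Razborov diagrams}, Publ. Math. IH\'ES 93 (2001).
\bibitem{Sp} P. Spaas, \emph{Hilbert-Schmidt stability for graph products}, arXiv:2603.02058.
\bibitem{Vo} D. Voiculescu, \emph{A strengthened asymptotic freeness result for random matrices with applications to free entropy}, Int. Math. Res. Not. (1998).
\bibitem{Wil} H. Wilton, \emph{Hall's theorem for limit groups}, Geom. Funct. Anal. 18 (2008).
\bibitem{Wis} D. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton University Press, 2021.
\end{thebibliography}

\end{document}
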